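\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\thet}{\vartheta}
\newcommand{\hM}{\widehat M}
\newcommand{\hT}{\widehat\Theta}
\newcommand{\hE}{\widehat E}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\kk}{\boldsymbol k}
\newcommand{\g}{\mathbf g}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\inter}[2]{(#1\,\|\,#2)}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Weyl Groups and Theta Functions}
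\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13F60}

\begin{abstract}
We determine, for an arbitrary exchange matrix, the multiplication of Laurent polynomial theta functions that intersect neither themselves nor each other. A finite set of such theta functions determines a Weyl group, and the theta functions occurring in their products multiply exactly as the orbit sums of that group. Cluster monomials correspond to the trivial group, Chebyshev polynomials correspond to the group of order two, and every finite Weyl group occurs. The hypothesis is equivalent to a Poisson commutativity condition. When all theta functions are Laurent polynomials, no lattice point in the closure of the $\g$-vector fan intersects itself. As an application, we show that certain mutation symmetries give linear recurrences whose characteristic roots are permuted by the Weyl group. This proves the conjecture of Galashin and Pylyavskyy that every affine~$\boxtimes$~finite $T$-system is Zamolodchikov integrable.
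\end{abstract}

\maketitle

\section{Introduction}

Gross, Hacking, Keel, and Kontsevich~\cite{GHKK} attached to each exchange matrix a family of theta functions $\thet_m$, indexed by a lattice and containing the cluster monomials. Reading and Stella~\cite{RS} single out two basic problems about them: to find the theta functions and to find the structure constants for their products. Both problems are hard, because the definition involves the walls of a scattering diagram, and these are seldom known explicitly.

Several of the known answers look alike. Theta functions along certain rays are Chebyshev polynomials in acyclic affine type~\cite{afftheta}, for marked surfaces~\cite{MandelQin}, and for some quivers with a double arrow~\cite{CMMM}. (The pattern goes back to~\cite{SZ}.) Each of these results uses the special form of the exchange matrix. Chebyshev polynomials are the orbit sums $x^k+x^{-k}$ for the Weyl group of order two. In this paper, we show that they are the first case of a theorem about all exchange matrices.

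The hypothesis of the theorem is easy to state. Suppose $\thet_a$ and $\thet_b$ are Laurent polynomials. They are \emph{non-intersecting} if $a$ pairs nonpositively with every exponent of the $F$-polynomial of~$\thet_b$, and vice versa. This is the vanishing of Cao's $F$-invariant~\cite{Cao}, an analog of the intersection number of two curves. A set is non-intersecting if every two of its elements, equal or not, are non-intersecting. Our main result, given in full as Theorem~\ref{main}, is the following.

\begin{Theorem}\label{intro main}
For any exchange matrix and any finite non-intersecting set of theta functions, there is a finite Weyl group $W$ such that the theta functions occurring in products of elements of the set multiply exactly as $W$-orbit sums of monomials.
\end{Theorem}

No group appears in the hypothesis. We find $W$ as a Galois group, and it can be read from faces of the given Laurent polynomials. The theorem gives all structure constants among these theta functions. It also expresses each $\thet_{km}$, for $m$ not intersecting itself, as the $k$th power sum of finitely many algebraic functions. In particular, the generating series of the $\thet_{km}$ is rational. (Series of this kind were considered for Grassmannians in~\cite{ALS}.) Every finite Weyl group occurs (Example~\ref{all W}).

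Section~\ref{app sec} contains applications. We show that a set is non-intersecting if and only if the theta functions occurring in its products Poisson commute (Proposition~\ref{poisson}). When all theta functions are Laurent polynomials, we show that the theorem applies to each lattice point in the closure of the $\g$-vector fan (Proposition~\ref{closure}). We then combine the theorem with the mutation of broken lines from~\cite{RS} to linearize a class of mutation symmetries that we call twists (Theorem~\ref{twist thm}). This has the following consequence, given in full as Theorem~\ref{T thm}.

\begin{Theorem}\label{intro T}
In every affine~$\boxtimes$~finite $T$-system, the values at each vertex satisfy a linear recurrence whose coefficients do not depend on time.
\end{Theorem}

Galashin and Pylyavskyy~\cite{GP} call this property \emph{Zamolodchikov integrability}, by analogy with the periodicity of finite~$\boxtimes$~finite systems (see~\cite{Keller}). They proved that it fails for all other bipartite recurrent quivers, classified the affine~$\boxtimes$~finite quivers, and conjectured Theorem~\ref{intro T}. Earlier cases include affine quivers~\cite{ARS,KS}, $Q$-systems of type $A$~\cite{DK}, and products of types $\hat A$ and $A$~\cite{GP,Pyl}. Our proof does not use the classification and allows skew-symmetrizable matrices.

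The main tool is a quantity that decreases along broken lines (Lemma~\ref{mono}). It is a form of the convexity along broken lines studied in \cite[Section~8]{GHKK} and by Cheung, Magee, Mandel, and Muller~\cite{CMMM}. The idea that extremal broken lines bend as much as possible or not at all is also in~\cite{CMMM}, where such lines are called taut. We give a direct proof because we need the case of equality. For a non-intersecting set, equality holds along \emph{every} relevant broken line, and this is the source of the Weyl group. Theorem~\ref{intro main} says nothing about theta functions that intersect themselves or that are infinite series.

\section{Scattering diagrams and theta functions}

We follow the conventions of~\cite{RS}, with principal coefficients, and list the results that we quote.

\subsection{Lattices and monomials}

Let $B=[b_{ij}]_{i,j\in I}$ be an exchange matrix, with positive integers $d_i$ such that $d_ib_{ij}=-d_jb_{ji}$. Let $N$ and $M$ be lattices with bases $(e_i)$ and $(f_i)$, paired by $\br{f_i,e_j}=\delta_{ij}/d_i$. (These are $N_{\rm uf}$ and $M^\circ_{\rm uf}$ in~\cite{RS}.) Vectors are rows. Each $n\in N$ gives $nB\in M$, and the form $\br{nB,n'}$ is skew-symmetric. Write $N^+$ for the set of nonzero $n\in N$ with nonnegative coordinates, and $|n|$ for the sum of the coordinates. For primitive $n$, let $n^\circ$ be the smallest positive multiple of $n$ in the lattice spanned by the $d_ie_i$.

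Let $V^*=M\otimes\R$ and let $D\subset V^*$ be the open positive orthant. A \emph{rational hyperplane} is a hyperplane $n^\perp$ with $n\in N$. A point of $V^*$ is \emph{generic} if it lies on none of them.

Set $\hM=M\oplus N$, and identify $m\in M$ with $(m,0)$. For $u=(m,n)$, write $\bar u=m$ and $z^u=z^m\sigma^n$, where the $z_i$ are the initial cluster variables and the $\sigma_i$ are the coefficients. We abbreviate $\br{\bar u,n}$ to $\br{u,n}$. For $n\in N$, set $\hat n=(nB,n)$ and $\zeta^n=z^{\hat n}$. The skew-symmetric form
\[
\Lambda\bigl((m,n),(m',n')\bigr)=\br{m,n'}-\br{m',n}-\br{nB,n'}
\]
vanishes on $M$ and satisfies
\begin{equation}\label{Lambda}
\Lambda(u,\hat n)=\br{u,n}.
\end{equation}
It defines a Poisson bracket by $\{z^u,z^v\}=\Lambda(u,v)z^{u+v}$.

\subsection{Theta functions}

Each wall of the cluster scattering diagram is a rational polyhedral cone of codimension one, contained in $n^\perp$ for a primitive $n\in N^+$. By \cite[Theorem~1.13]{GHKK}, we may take its scattering term to be $(1+\zeta^{kn})^a$ for positive integers $k$ and~$a$. For each $r$, only finitely many walls have $|kn|\le r$. If $v$ lies on $n^\perp$ and on no other rational hyperplane, let $\tau_v$ be the product of the scattering terms of the walls containing $v$. Crossing $n^\perp$ at $v$, from the side where $n$ is positive to the side where it is negative, acts by
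\begin{equation}\label{cross}
z^w\mapsto z^w\tau_v^{\br{w,n^\circ}}.
\end{equation}
This is a Poisson automorphism fixing each $\sigma_i$.

A \emph{broken line} for $u\in\hM$ with generic endpoint $Q$ is a piecewise linear path $\gamma\colon(-\infty,0]\to V^*$ with $\gamma(0)=Q$ and finitely many domains of linearity. Each domain has a label $cz^w$ and velocity $-\bar w$, and the unbounded domain has label $z^u$. At a bend $v\in n^\perp$, the label $cz^w$ is multiplied by a nonconstant term of $\tau_v^{|\br{w,n^\circ}|}$. The bend is \emph{maximal} if $\tau_v$ is a polynomial and the term of top degree is used. That term has coefficient~$1$. If $\bar u=0$, the only broken line is constant.

The sum of the last labels of all these broken lines is $\thet_{Q,u}=z^uF_{Q,u}$. Here $F_{Q,u}$ is a power series in the $\zeta_i=\zeta^{e_i}$ with nonnegative integer coefficients and constant term~$1$. The \emph{degree} of a term $z^u\zeta^n$ is $|n|$. For $Q\in D$ we write $\thet_u=z^uF_u$, so that $\thet_{(m,n)}=\sigma^n\thet_m$. Let $\hT\subseteq\hM$ be the set of $u$ for which $\thet_u$ is a Laurent polynomial, and let $\Theta=\hT\cap M$.

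\begin{enumerate}[label=(T\arabic*)]
\item\label{T path} The product of the wall crossings along a path from $Q$ to $Q'$ depends only on the endpoints, and it takes $\thet_{Q,u}$ to $\thet_{Q',u}$ \cite[Theorems~1.12 and~3.5]{GHKK}.
\item\label{T struct} We have $\thet_u\thet_v=\sum_wa(u,v,w)\thet_w$, where $a(u,v,w)$ is the coefficient of $z^w$ in $\thet_{Q,u}\thet_{Q,v}$ for every generic $Q$ close enough to $\bar w$ \cite[Proposition~6.4]{GHKK}. We say that $\thet_w$ \emph{occurs} if its coefficient is positive. In particular, $\thet_{u+v}$ occurs.
\item\label{T finite} If $u,v\in\hT$, then finitely many $\thet_w$ occur in $\thet_u\thet_v$, all with $w\in\hT$. For $k\ge1$, we have $ku\in\hT$ if and only if $u\in\hT$ \cite[Theorems~0.3 and~7.5]{GHKK}. If $m\in M$ has nonnegative coordinates, then $\thet_m=z^m$.
\end{enumerate}
By positivity of the scattering terms, multiplying every exponent of a broken line for $u$ by $k\ge1$ gives a broken line for $ku$ with the same image. Hence:
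\begin{enumerate}[label=(T\arabic*),resume]
\item\label{T scale} If $z^w$ occurs in $\thet_{Q,u}$, then $z^{kw}$ occurs in $\thet_{Q,ku}$. If $\thet_w$ occurs in $\thet_u\thet_v$, then $\thet_{kw}$ occurs in $\thet_{ku}\thet_{kv}$.
\end{enumerate}

\subsection{Mutation}

Write $[x]_+=\max(x,0)$. The mutation map $\eta_k^B$ takes $m\in V^*$ to $m'$, where
\[
m'_k=-m_k\qquad\text{and}\qquad m'_j=m_j+[m_k]_+[b_{kj}]_+-[-m_k]_+[-b_{kj}]_+\quad\text{for }j\ne k.
\]
Composing along a sequence $\kk$ gives $\eta_\kk^B$. The \emph{$\g$-vector fan} consists of the preimages of the closed positive orthant under these maps, and their faces. Prescribing a strict sign for the mutated coordinate at each step of $\kk$ defines an open convex cone $\Sigma$. If it is nonempty, we call it an \emph{open domain}. On its closure, $\eta_\kk^B$ agrees with some $E\in\GL(M)$.

\begin{enumerate}[label=(M\arabic*)]
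\item\label{M F} Mutation maps carry $\Theta$ to the corresponding set for the mutated matrix \cite[Propositions~3.6 and~7.1]{GHKK}. For $m\in\Theta$, use primes for objects attached to $\mu_k(B)$. Written in terms of $F$-polynomials, \cite[Theorem~4.2]{RS} says
\[
(1+\zeta'_k)^{-[m_k]_+}F'_{m'}(\zeta')=(1+\zeta_k)^{-[-m_k]_+}F_m(\zeta),
\]
where $\zeta'_k=\zeta_k^{-1}$ and $\zeta'_i=\zeta_i\zeta_k^{[b_{ik}]_+}(1+\zeta_k)^{-b_{ik}}$ for $i\ne k$.
\end{enumerate}
Now let $\kk$ be a \emph{mutation symmetry}, so that $\mu_\kk(B)=B$, and write $\eta=\eta_\kk^B$. For $u\in\hT$, let $\bar\thet_u$ be the result of setting all $\sigma_i=1$ in $\thet_u$. Let $\Phi$ be the automorphism of $\Q(z_i:i\in I)$ that takes the cluster obtained by mutating along $\kk$ to the initial cluster.
\begin{enumerate}[label=(M\arabic*),resume]
\item\label{M Phi} We have $\Phi(\bar\thet_m)=\bar\thet_{\eta(m)}$ for $m\in\Theta$ \cite[Proposition~2.6 and Theorem~4.2]{RS}.
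\item\label{M orbit} If $\thet_w$ occurs in a product of theta functions $\thet_m$ with $m\in\Theta$ fixed by $\eta$, then $\bar w$ has a finite $\eta$-orbit \cite[Theorem~5.1]{RS}.
\item\label{M lines} Let $\Sigma$ be an open domain with linear map $E$. Define $n\mapsto n^*$ on $N$ by $\br{mE,n^*}=\br{m,n}$, and set $\hE(m,n)=(mE,n^*)$. Then $\hE\hat n=\widehat{n^*}$. There is a map $\hat\eta\colon\hM\to\hM$ lifting $\eta$ such that, for generic $Q\in\Sigma$, applying $\hE$ to exponents takes $\thet_{Q,u}$ to $\thet_{QE,\hat\eta(u)}$.
\end{enumerate}
Statement~\ref{M lines} is the bijection of broken lines in \cite[Lemma~4.9]{RS}. Indeed, that bijection applies one monomial substitution to all last labels, and multiplies them by a coefficient monomial that depends only on the initial exponent. Thus $F_{QE,\eta(m)}$ is obtained from $F_{Q,m}$ by substituting $\zeta^{n^*}$ for $\zeta^n$ and multiplying by some $\zeta^a$. Here $a$ depends only on $m$ and $\Sigma$, and $mE=\eta(m)+aB$. We take $\hat\eta(m,n)=(\eta(m),n^*-a)$.

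\section{Intersections of theta functions}

\subsection{Intersection numbers}

For $u\in\hT$ and $v\in V^*$, define
\[
h_u(v)=\max\{\br{v,n}:\zeta^n\text{ occurs in }F_u\}\ge0.
\]
The \emph{$v$-face} of $\thet_u$ is the sum of its terms $cz^u\zeta^n$ with $\br{v,n}=h_u(v)$. The \emph{intersection number} of $a,b\in\Theta$ is $\inter ab=h_a(b)+h_b(a)$. A set $\A\subseteq\Theta$ is \emph{non-intersecting} if $\inter ab=0$ for all $a,b\in\A$, including $a=b$. We also use a nonsymmetric version. For $v\in\hM\otimes\R$, set
\[
[v,u]=\max\{\Lambda(v,w):z^w\text{ occurs in }\thet_u\}=\Lambda(v,u)+h_u(\bar v).
\]
These are the $F$-invariant and the tropical invariant of~\cite{Cao}, in our conventions. The next lemma is due to Cao, and we include the short proof.

\begin{Lemma}\label{invariance}
Intersection numbers are preserved by mutation maps. If $\inter ab=0$, then no coordinate has strictly opposite signs in $a$ and $b$.
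\end{Lemma}

\begin{proof}
Both sides of~\ref{M F} are subtraction-free, so we may tropicalize, sending $\zeta_i$ to $\br{v,e_i}$ and sums to maxima. Then $\zeta'_i$ is sent to $\br{v',e_i}$, where $v'=\eta_k^B(v)$. We obtain
\[
h'_{m'}(v')-[m_k]_+[-v_k]_+/d_k=h_m(v)-[-m_k]_+[v_k]_+/d_k.
\]
Adding the cases $(m,v)=(a,b)$ and $(m,v)=(b,a)$ proves the first assertion. If $a_i<0$, then a broken line with one bend, at $e_i^\perp$, shows that $\zeta_i$ occurs in $F_a$. So $b_i>0$ would give $h_a(b)>0$.
\end{proof}

\subsection{Faces}

For $v\in V^*$ and $r\ge1$, consider the hyperplanes $n^\perp$ with $n\in N^+$ and $|n|\le r$ that do not contain $v$. Let $U_r(v)$ be the set of points strictly on the same side as $v$ of each of them. This is an open convex cone containing $v$. Modulo terms of degree greater than $r$, a path in $U_r(v)$ crosses only walls whose normal $n$ has $\br{v,n}=0$.

\begin{Lemma}\label{face}
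Let $u\in\hT$ and $v\in V^*$, and let $Q$ be generic.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $Q\in v+D$, then every term $cz^u\zeta^n$ of $\thet_{Q,u}$ has $\br{v,n}\le h_u(v)$. The terms with equality add up to the $v$-face of $\thet_u$.
\item If $Q\in U_r(v)$, then the inequality holds for all terms of degree at most $r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $Q=v+P$ with $P\in D$. The ray $\{v+sP:s\ge1\}$ eventually enters $D$. If it meets $n^\perp$ with $n\in N^+$, then $\br{v,n}=-s\br{P,n}<0$. Up to any given degree, a small perturbation of the ray is a path crossing only such walls. Each crossing multiplies a monomial by $1$ plus terms on which $v$ is negative, so (1) follows from~\ref{T path}. For (2), note that $U_r(v)$ meets $v+D$ and that, up to degree $r$, wall crossings inside $U_r(v)$ preserve the grading by $\br{v,\cdot\,}$.
\end{proof}

If $v$ lies on exactly one rational hyperplane $n^\perp$, with $n$ primitive, then the $v$-face of $\thet_u$ has the form $z^xG(\zeta^n)$ for a polynomial $G$ with $G(0)>0$. We call $\deg G$ the \emph{length} of the face. Degrees of $G$ and $\tau_v$ are taken in the variable $\zeta^n$.

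\begin{Lemma}\label{edge}
In this situation, if $n\in N^+$ and $\br{x,n}<0$, then $\deg G\ge|\br{x,n^\circ}|\deg\tau_v$.
\end{Lemma}

\begin{proof}
Fix a bound on degrees, and choose generic points $Q^\pm\in v\pm D$ very close to~$v$. By Lemma~\ref{face}, the part of $\thet_{Q^+,u}$ on which $v$ is largest is $z^xG$. By~\eqref{cross}, the corresponding part of $\thet_{Q^-,u}$ is $z^xG\tau_v^{\br{x,n^\circ}}$, up to the chosen bound. Since the bound is arbitrary, $G_-=G\tau_v^{\br{x,n^\circ}}$ has nonnegative coefficients. Its constant term is positive, and $G=G_-\tau_v^{|\br{x,n^\circ}|}$.
\end{proof}

The following lemma passes from terms of theta functions to structure constants.

\begin{Lemma}\label{extract}
Let $u,v\in\hM$ and let $U\subseteq V^*$ be an open cone containing $\bar v$. If $z^w$ occurs in $\thet_{Q,u}$ for every generic $Q\in U$, then $\thet_{kv+w}$ occurs in $\thet_{kv}\thet_u$ for all large $k$.
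\end{Lemma}

\begin{proof}
For large $k$, the point $k\bar v+\bar w$ is in $U$. For generic $Q$ near it, $z^{kv}z^w$ occurs in $\thet_{Q,kv}\thet_{Q,u}$. Apply~\ref{T struct}.
\end{proof}

\subsection{Monotonicity along broken lines}

\begin{Lemma}\label{generic}
Each point of a broken line with generic endpoint lies on at most one rational hyperplane, and the broken line is transverse to that hyperplane.
\end{Lemma}

\begin{proof}
We work backward from the endpoint. Suppose a domain with velocity $-m$ ends at a point $y$ that lies on no rational hyperplane containing $m$. This holds for the last domain. Then no point of $y+\R m$ lies on such a hyperplane. No point of $y+\R m$ lies on two rational hyperplanes either, because a rational combination of their normals would vanish on $m$. If the domain begins with a bend on $n^\perp$, then the preceding velocity is also transverse to $n^\perp$, because $\br{nB,n}=0$. So the assumption holds for the preceding domain.
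\end{proof}

Let $\gamma$ be a broken line for $p\in\hM$ with generic endpoint, and let $u\in\hT$. Write $w(t)$ for the exponent labeling $\gamma$ at time $t$. For all but finitely many $t$, the $\gamma(t)$-face of $\thet_u$ is a single term, and we write $u(t)$ for its exponent.

\begin{Lemma}\label{mono}
The function $\Lambda(w(t),u(t))$ equals $[p,u]$ for $t\ll0$ and is weakly decreasing. More precisely, suppose $\gamma$ crosses $n^\perp$ at $v$, where $n$ is primitive and is in $N^+$ if $\gamma$ bends there. Suppose $w(t)$ changes by $j\hat n$, with $j\ge0$. Let $\delta$ be the length of the $v$-face of $\thet_u$, and set $c=\br{w(t),n}$ and $b=\br{u(t),n}$. Then:
\begin{enumerate}[label=\rm(\arabic*)]
\item $u(t)$ changes by $-\sgn(c)\delta\hat n$.
\item $\Lambda(w(t),u(t))$ decreases by $\delta|c|+jb$, and this number is nonnegative.
\item If this number is zero, $j>0$, and $b\neq0$, then $\delta>0$ and the bend is maximal.
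\end{enumerate}
\end{Lemma}

\begin{proof}
For $t\ll0$, we have $w(t)=p$ and $\gamma(t)=\gamma_0+|t|\bar p$ for a fixed $\gamma_0$. So $u(t)$ is an exponent in the $\bar p$-face, and $\Lambda(p,u(t))=[p,u]$.

The numbers $b$ and $c$ are the same on both sides of $v$, and $c\ne0$ by Lemma~\ref{generic}. The velocity is $-\bar w(t)$, so $\gamma$ passes to the side where $n$ has sign $-\sgn(c)$. This gives (1), and the formula in (2) follows from~\eqref{Lambda}. If $j=0$ or $b\ge0$, the number $\delta|c|+jb$ is nonnegative. Otherwise, write $n^\circ=\kappa n$. Lemma~\ref{edge} and the definition of a bend give
\[
\delta|c|\ge\kappa|b||c|\deg\tau_v\ge j|b|.
\]
Under the hypotheses of (3), $b$ is negative and both inequalities are equalities. Thus $\delta>0$ and $j=\kappa|c|\deg\tau_v$.
\end{proof}

\begin{Proposition}\label{sublinear}
Let $u,u',v\in\hT$. If $\thet_w$ occurs in $\thet_u\thet_{u'}$, then
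\[
[v,w]\le[v,u]+[v,u']\qquad\text{and}\qquad[w,v]\le[u,v]+[u',v].
\]
Also $[kv,u]=[v,ku]=k[v,u]$ for $k\ge1$.
\end{Proposition}

\begin{proof}
By positivity, every monomial of $\thet_w$ is a monomial of $\thet_u\thet_{u'}$. This gives the first inequality and, with~\ref{T scale}, the last assertion. For the second inequality, take a generic $Q$ so close to $\bar w$ that~\ref{T struct} applies and the exponent $x$ of the $Q$-face of $\thet_v$ belongs to the $\bar w$-face. There are broken lines for $u$ and $u'$ ending at $Q$ whose last exponents $w_1$ and $w_2$ add up to $w$. By Lemma~\ref{mono},
\[
[w,v]=\Lambda(w_1,x)+\Lambda(w_2,x)\le[u,v]+[u',v].\qedhere
\]
\end{proof}

\section{The Weyl group of a non-intersecting set}\label{Weyl sec}

Throughout this section, $B$ is arbitrary and $\A\subseteq\Theta$ is a finite non-intersecting set. Let $S$ be the set of $p\in\hM$ such that, for some $k\ge1$, $\thet_{kp}$ occurs in a monomial in the $\thet_a$ with $a\in\A$. Let $L\subseteq\hM$ be the group generated by $S$, let $L_\R$ be its real span, and let $R$ be the $\Z$-span of $\{\thet_p:p\in S\}$.

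\begin{Theorem}\label{main}
The set $S$ is contained in $\hT$, and $R$ is a ring. There is a finite reflection group $W\subset\GL(L)$ and a closed chamber $C\subseteq L_\R$ for $W$ with the following properties, where $K$ is the cone spanned by the $W$-orbits of the elements of $\A$.
\begin{enumerate}[label=\rm(\arabic*)]
\item $S=K\cap C\cap L$.
\item The map $\thet_p\mapsto\sum_{w\in Wp}z^w$ is a ring isomorphism from $R$ to $\Z[K\cap L]^W$.
\item For $p\in S$ and $q$ in the relative interior of $K\cap C$, the orbit sum $\sum_{w\in Wp}z^w$ is the $\bar q$-face of $\thet_p$.
\end{enumerate}
\end{Theorem}

Thus, for $p_1,p_2,s\in S$, the structure constant $a(p_1,p_2,s)$ is the number of pairs in $Wp_1\times Wp_2$ with sum $s$. Taking $\A=\{m\}$ gives the following corollary.

\begin{Corollary}\label{power sums}
Suppose $m\in\Theta$ and $\inter mm=0$. There is a monic polynomial with coefficients in $R$ such that $\thet_{km}$ is the sum of the $k$th powers of its roots for all $k\ge1$. Its roots correspond to the orbit $Wm$, and its Galois group over the fraction field of $R$ is $W$.
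\end{Corollary}

\begin{Example}\label{Kronecker}
Let $B=\left[\begin{smallmatrix}0&2\\-2&0\end{smallmatrix}\right]$ and $m=f_1-f_2$. Then $F_m=1+\zeta_2+\zeta_1\zeta_2$, and $m$ pairs with the three exponents to give $0$, $-1$, and $0$. So $\inter mm=0$. The $m$-face of $\thet_m$ is $z^m+\sigma_1\sigma_2z^{-m}$. The group $W$ exchanges these two terms, and $\thet_{km}$ corresponds to $z^{km}+(\sigma_1\sigma_2)^kz^{-km}$. This is the Chebyshev rule.
\end{Example}

The proof of Theorem~\ref{main} has three steps. We expand the theta functions near a point of the cone spanned by $S$, we describe the broken lines that contribute there, and we apply Galois theory.

\subsection{Expansion near the cone}

Let $\C$ be the convex cone spanned by $S$.

\begin{Lemma}\label{cone}
We have $S\subseteq\hT$, $S=\C\cap\hM$, and $L=L_\R\cap\hM$. The span $R$ is a ring. For $p,s\in S$, we have $[p,s]=\Lambda(p,s)=0$. If $\zeta^n$ occurs in $F_s$ for some $s\in S$, then $\br{x,n}\le0$ for all $x$ in the closure $\overline\C$.
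\end{Lemma}

\begin{proof}
By~\ref{T struct}--\ref{T scale}, $S\subseteq\hT$, and every theta function occurring in $\thet_p\thet_s$ is indexed by an element of $S$. So $R$ is a ring and $S$ is closed under addition. Since $kp\in S$ implies $p\in S$, we get $S=\C\cap\hM$. The lattice points of a cone generate all lattice points in its span, so $L=L_\R\cap\hM$.

For $a,b\in\A$, we have $[a,b]=h_b(a)=0$. Proposition~\ref{sublinear}, applied in each variable, gives $[p,s]\le0$ for all $p,s\in S$. But $[p,s]+[s,p]=h_s(\bar p)+h_p(\bar s)\ge0$. Therefore $[p,s]$, $h_s(\bar p)$, and $\Lambda(p,s)$ all vanish.
\end{proof}

Fix $q$ in the relative interior of $\C$ such that every $n\in N$ with $\br{q,n}=0$ is orthogonal to all of $L$. This excludes only countably many hyperplanes in $L_\R$. Write $U_r=U_r(\bar q)$. Let $U_r^-$ be the set of $Q\in U_r$ such that $\br{Q,n}<0$ for all $n\in N^+$ with $|n|\le r$ and $\br{q,n}=0$. It contains all points of $\bar q-D$ that are close enough to $\bar q$.

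Modulo terms of degree greater than $r$, the product of wall crossings from $D$ to a generic $Q\in U_r^-$ does not depend on $Q$. Letting $r\to\infty$, we obtain a ring homomorphism $X$ from $\Q[\hM]$ to the ring of finite sums of elements of the spaces $z^u\Q[[\zeta]]$. It is Poisson and fixes each $\sigma_i$. It is injective, because $X(z^u)$ is $z^u$ times a series with constant term~$1$. By~\ref{T path}, $X(\thet_u)$ agrees with $\thet_{Q,u}$ up to degree $r$ for generic $Q\in U_r^-$.

\begin{Lemma}\label{in L}
For $p\in S$, the series $\chi_p=X(\thet_p)$ is the $\bar q$-face of $\thet_p$, and all of its exponents are in $L$.
\end{Lemma}

\begin{proof}
Fix $r$ and work up to degree $r$. The walls crossed by a path in $U_r$ have normals orthogonal to $L$, so crossing them fixes $z^w$ for each $w\in L$.

Suppose that, for some generic $Q\in U_r$, a monomial $z^w$ with $w\notin L$ occurs in $\thet_{Q,p}$. Choose $Q$ and $w$ so that its degree is as small as possible. All terms of smaller degree are fixed by wall crossings in $U_r$, and a wall crossing changes any other monomial only by terms of higher degree. So $z^w$ occurs in $\thet_{Q,p}$ for every generic $Q\in U_r$. Choose $v\in S$ with $\bar v\in U_r$. By Lemma~\ref{extract}, $\thet_{kv+w}$ occurs in $\thet_{kv}\thet_p$ for large $k$. Then $kv+w\in S$, so $w\in L$, a contradiction.

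Hence $\thet_{Q,p}$ is independent of $Q\in U_r$, and each of its terms $cz^p\zeta^n$ has $\hat n\in L$. For such a term, $\br{q,n}=\Lambda(q,\hat n)=0=h_p(\bar q)$. Taking $Q\in\bar q+D$ and applying Lemma~\ref{face} identifies $\thet_{Q,p}$ with the $\bar q$-face.
\end{proof}

\subsection{Maximal bends}

By Lemma~\ref{cone}, if $Q\in\bar q-D$ and $s\in S$, then
\begin{equation}\label{neg}
\br{Q,n}<0\quad\text{for every nonconstant monomial $\zeta^n$ of $F_s$}.
\end{equation}
In particular, the $Q$-face of $\thet_s$ is $z^s$.

\begin{Lemma}\label{taut}
Let $\gamma$ be a broken line for $p\in S$ with generic endpoint $Q\in\bar q-D$, and suppose its last exponent $w_\gamma$ is in $L$. Then every bend of $\gamma$ is maximal. If $w_\gamma\in\overline\C$, then $\gamma$ has no bends.
\end{Lemma}

\begin{proof}
Choose $u_1,\dots,u_k\in S$ spanning $L_\R$, and apply Lemma~\ref{mono} to each $u_i$. The function $\Lambda(w(t),u_i(t))$ starts at $[p,u_i]=0$. By~\eqref{neg}, it ends at $\Lambda(w_\gamma,u_i)=0$. Being monotone, it is constant. Thus $\delta_i|c|+jb_i=0$ at every crossing, where $\delta_i$ and $b_i$ are the numbers $\delta$ and $b$ for~$u_i$.

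It follows that $u_i(t)$ changes at the crossing by $-\sgn(c)\delta_i\hat n=(j/c)b_i\hat n$. The exponent $w(t)$ changes by $(j/c)c\hat n$. So $w(t)$ and all of the $u_i(t)$ change by the same invertible linear map
\[
x\mapsto x+(j/c)\br{x,n}\hat n,
\]
which is the identity if there is no bend. At time $0$, the vector $w(0)=w_\gamma$ is a linear combination of the $u_i(0)=u_i$. Therefore $w(t)$ is a linear combination of the $u_i(t)$ at all times. At a bend we have $c\ne0$, so some $b_i\ne0$. By Lemma~\ref{mono}(3), the bend is maximal and $\delta_i>0$.

Suppose $\gamma$ has a bend, and consider the last one. It is at a point $v=Q+t\bar w_\gamma$ with $t>0$. After it, each $u_i(t)$ equals $u_i$. For an index with $\delta_i>0$, the $v$-face of $\thet_{u_i}$ thus contains $z^{u_i}$ and another term. So $\br{v,n'}=0$ for some nonconstant monomial $\zeta^{n'}$ of $F_{u_i}$. If $w_\gamma\in\overline\C$, this contradicts~\eqref{neg} and Lemma~\ref{cone}.
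\end{proof}

\begin{Lemma}\label{Adams}
Let $p\in S$ and write $\chi_p=\sum_iz^{w_i}$, repeating terms according to their coefficients.
\begin{enumerate}[label=\rm(\arabic*)]
\item $\chi_{kp}=\sum_iz^{kw_i}$ for all $k\ge1$.
\item Exactly one $w_i$ lies in $\overline\C$, and it is $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $r$ larger than the degrees of the terms of $\chi_{kp}$ and larger than $k$ times the degrees of the terms of $\chi_p$. Choose a generic $Q\in U_r^-\cap(\bar q-D)$. Then $\chi_{kp}$ is a sum over the broken lines for $kp$ that end at $Q$ and have degree at most $r$. Likewise, $\chi_p$ is a sum over those for $p$ of degree at most $r/k$. By Lemmas~\ref{in L} and~\ref{taut}, all bends of these broken lines are maximal, so each line has coefficient~$1$.

At a maximal bend, the exponent $w$ changes by $|\br{w,n^\circ}|(\deg\tau_v)\hat n$, which is homogeneous in $w$. So multiplying all exponents by $k$ is a bijection from the broken lines for $\chi_p$ to those for $\chi_{kp}$. This proves (1). Assertion (2) is the last statement of Lemma~\ref{taut}.
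\end{proof}

\subsection{The Galois group}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $R_\Q\subseteq\Q[L]$ be the $\Q$-span of the $\chi_p$ for $p\in S$, and let $\mathcal F$ be its fraction field.

\emph{The group.}
By Lemma~\ref{Adams}(1) and Newton's identities, for each $p\in S$ the polynomial $\prod_i(T-z^{w_i})$ has coefficients in $R_\Q$. Finitely many elements of $S$ generate $L$. So the fraction field of $\Q[L]$ is the splitting field over $\mathcal F$ of a product of these polynomials. Let $W$ be its Galois group. Each element of $W$ takes $z^p$, for $p\in S$, to one of the monomials $z^{w_i}$. Hence $W$ acts faithfully on $L$ by lattice automorphisms, and each $\chi_p$ is $W$-invariant.

\emph{The orbit sums.}
For now, let $K$ be the cone spanned by the exponents of the $\chi_a$ for $a\in\A$. It is rational, polyhedral, and $W$-invariant. By the definition of $S$, positivity, and Lemma~\ref{Adams}(1), it contains the exponents of every $\chi_p$. Define $\xi(m,n)=|n|$. Then $p$ is the unique exponent of $\chi_p$ on which $\xi$ is smallest. Choose a translation-invariant total order on $L$ that refines the order given by $\xi$. The least exponent of any nonzero element of $R_\Q$ is then in $S$.

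Let $O\subseteq K\cap L$ be a $W$-orbit, with orbit sum $o$ and least element $w$. Then $o\in\mathcal F$. Each monomial of $o$ has a power that is a product of monomials of the $\chi_a$, so $o$ is integral over $R_\Q$. Thus $R_\Q[o]$ is a finite $R_\Q$-module inside $\mathcal F$, and there is a nonzero $y\in R_\Q$ with $yo^k\in R_\Q$ for all $k$. If $s$ is the least exponent of $y$, then $s+kw\in S$ for all $k$. Therefore $w\in\overline\C$.

Every orbit of exponents of $\chi_p$ thus meets $\overline\C$. By Lemma~\ref{Adams}(2), $\chi_p=\sum_{w\in Wp}z^w$. In particular, $K$ is the cone in the statement. If $w\in K\cap L$, then a multiple of $w$ is an exponent in a monomial in the $\chi_a$, so this multiple is in $WS$. Hence $w\in WS$. We conclude that the $\chi_p$ are all of the orbit sums in $\Z[K\cap L]$, which proves (2).

\emph{The reflections.}
Let $C=\{x\in L_\R:\xi(x)\le\xi(gx)\text{ for all }g\in W\}$, a rational polyhedral cone. Each orbit in $K\cap L$ has a unique element minimizing $\xi$, namely its element in $S$. This gives (1). Averaging an interior point of $K$ gives a $W$-fixed rational point in the interior of $K$. By adding a large multiple of this point and scaling, we see that every orbit of rational points of $L_\R$ meets $C$ exactly once. In particular, the cones $gC$ cover $L_\R$.

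Each facet of $C$ is covered by the cones $gC$ with $g\neq1$, so one of them meets the facet in a set of full dimension. Every rational point $x$ of this intersection has $g^{-1}x\in C$, and so is fixed by $g$. Thus $g$ is a reflection in the hyperplane of the facet. Let $W'$ be the subgroup generated by these reflections. Fix a $W$-invariant Euclidean metric and an interior point of $C$. In any $W'$-orbit, a point nearest to the chosen point lies in $C$. Applying this to $gx$, for a rational $x\in C$ with trivial stabilizer, gives $g\in W'$. So $W$ is a reflection group. No reflecting hyperplane meets the interior of $C$, so $C$ is a chamber.

Finally, $\C=K\cap C$ by (1). By Lemma~\ref{cone}, the $\bar q$-face of $\thet_p$ is the same for all $q$ in the relative interior of $\C$. So (3) follows from Lemma~\ref{in L}.
\end{proof}

\section{Applications}\label{app sec}

\subsection{Recognizing non-intersecting sets}

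The first proposition shows that Theorem~\ref{main} describes all Poisson commutative families of the following kind.

\begin{Proposition}\label{poisson}
A finite set $\A\subseteq\Theta$ is non-intersecting if and only if the theta functions occurring in monomials in $\{\thet_a:a\in\A\}$ pairwise Poisson commute.
\end{Proposition}

\begin{proof}
If $\A$ is non-intersecting, then $X$ is an injective Poisson map taking $R$ into $\Q[L]$, and $\Lambda$ vanishes on $L$. So $R$ is Poisson commutative.

Conversely, suppose $h_b(a)>0$ for some $a,b\in\A$. Let $z^w$ be a monomial of smallest degree $r$ in the $a$-face of $\thet_b$. Up to degree $r$, wall crossings in $U_r(a)$ preserve the grading by $\br{a,\cdot\,}$ and the lowest terms of each graded piece. By Lemma~\ref{face}, $z^w$ therefore occurs in $\thet_{Q,b}$ for every generic $Q\in U_r(a)$. By Lemma~\ref{extract}, $\thet_{ka+w}$ occurs in $\thet_a^k\thet_b$ for large $k$. The lowest term of $\{\thet_a,\thet_{ka+w}\}$ has coefficient $\Lambda(a,w)=h_b(a)\neq0$.
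\end{proof}

The hypothesis $\Theta=M$ in the next results holds, for example, if $B$ has a maximal green sequence \cite[Proposition~0.14]{GHKK}.

\begin{Proposition}\label{closure}
Suppose $\Theta=M$. If $m\in M$ is in the closure of the $\g$-vector fan, then $\inter mm=0$, so Theorem~\ref{main} and Corollary~\ref{power sums} apply to $m$.
\end{Proposition}

\begin{proof}
By Proposition~\ref{sublinear}, $h_m(v)$ is subadditive and positively homogeneous in $m$, as it is in $v$. Hence $|h_m(v)-h_{m'}(v)|$ is bounded by a constant times $\|m-m'\|\,\|v\|$. So the intersection number extends to a continuous function on $V^*\times V^*$, positively homogeneous in each variable. We have $\inter mm=0$ on the positive orthant, and so on the whole $\g$-vector fan by Lemma~\ref{invariance}.
\end{proof}

\subsection{Twists and linear recurrences}

A mutation symmetry is a \emph{twist} if it has an open domain $\Sigma$ whose linear map $E$ satisfies
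\[
(E-1)^2=0\qquad\text{and}\qquad\Sigma\cap\im(E-1)\neq\varnothing.
\]
Given a twist, choose a finite set $\A$ of lattice points in $\overline\Sigma\cap\im(E-1)$ that spans $\im(E-1)$ and whose sum $\lambda$ is in $\Sigma$.

\begin{Lemma}\label{twist lem}
Suppose $\Theta=M$. Then $\A$ is non-intersecting. In the notation of Section~\ref{Weyl sec}, $\bar q\in\Sigma$, and both $\eta$ and $E$ fix $\bar p$ for every $p\in S$.
\end{Lemma}

\begin{proof}
Let $a,b\in\A$. Both are fixed by $E$, and so by $\eta$. Choose $m\in M$ such that $m(E-1)=ja$ with $j\ge1$. After adding a multiple of $\lambda$, we may assume $m\in\Sigma$. Then $\eta^k(m)=m+kja$ for all $k\ge0$. By Lemma~\ref{invariance}, $h_b(m+kja)\le\inter mb$ for all $k$, and so $h_b(a)=0$.

Let $p\in S$. Since $\lambda\in S$, Lemma~\ref{cone} gives $\inter{\bar p}\lambda=0$. Thus $\inter{\eta^k(\bar p)}\lambda=0$ for all $k$. Applying Lemma~\ref{invariance} at each step of the mutation sequence, we see that $\eta^k(\bar p)\in\overline\Sigma$. So $\eta^k(\bar p)=\bar p+k\bar p(E-1)$. This orbit is finite by~\ref{M orbit}, so $\bar p$ is fixed. Finally, $q-\varepsilon\lambda\in\C$ for small $\varepsilon>0$, so $\bar q\in\overline\Sigma+\Sigma=\Sigma$.
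\end{proof}

Let $W$ be the Weyl group of $\A$, and let $x\in L$. Choose a $W$-fixed point $\kappa\in S$ far enough into the interior of $K$. Then the coefficients of
\[
z^\kappa\prod_{x'\in Wx}(T-z^{x'})
\]
lie in $\Z[K\cap L]^W=X(R)$. Pulling them back to $R$ and setting all $\sigma_i=1$ gives a polynomial in $T$ that we call a \emph{Weyl polynomial}. Its leading coefficient $\bar\thet_\kappa$ is nonzero. Its coefficients are fixed by $\Phi$, by~\ref{M Phi} and Lemma~\ref{twist lem}.

\begin{Theorem}\label{twist thm}
Suppose $\Theta=M$, and let $\Phi$ be the automorphism given by a twist. There is an integer $H\ge1$ such that, for every $m\in M$, some product $P$ of Weyl polynomials satisfies $P(\Phi^H)\bar\thet_m=0$.
\end{Theorem}

The proof uses the following lemma, which holds for any finite non-intersecting set.

\begin{Lemma}\label{finite charges}
Let $u\in\hT$. As $w$ runs over the exponents of $X(\thet_u)$, only finitely many linear functions $\Lambda(\,\cdot\,,w)$ on $L$ arise.
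\end{Lemma}

\begin{proof}
Each $w$ is the last exponent of a broken line for $u$ ending at a point of $\bar q-D$ close to $\bar q$. Lemma~\ref{mono} and~\eqref{neg} give $\Lambda(s,w)\ge-[u,s]$ for all $s\in S$. Lemma~\ref{face}(2) gives $\Lambda(q,w)\le[q,u]$. Given $s\in S$, we can write $q$ as a positive multiple of $s$ plus a nonnegative combination of elements of $S$. So $\Lambda(s,w)$ is also bounded above. The values of $\Lambda$ on $\hM$ form a discrete set, and finitely many elements of $S$ span $L_\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twist thm}]
Write $\bar L$ for the projection of $L$ to $M$, and $\bar L_\R$ for its real span. Then $\im(E-1)\subseteq\bar L_\R$, and $E$ fixes $\bar q$. Let $Q\in\bar q-D$ be generic and close to $\bar q$. Then $Q\in\Sigma$, and $QE-Q$ is a small vector in $\bar L_\R$. Every $n$ orthogonal to $q$ is orthogonal to this vector. So for each $r$, both $Q$ and $QE$ lie in $U_r^-$ once $Q$ is close enough to $\bar q$. Comparing one coefficient at a time in~\ref{M lines}, we obtain
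\begin{equation}\label{equivariant}
X(\thet_{\hat\eta(u)})=\hE X(\thet_u)\qquad\text{for all }u\in\hM.
\end{equation}

We have $(\hE-1)^2=0$, so $\hE^kw=w+k\ell(w)$, where $\ell=\hE-1$. If $w=m+\hat n$ is an exponent of $X(\thet_m)$, then $\ell(w)=\ell(m)+\widehat{n^*}-\hat n$. For $v\in V^*$, we have $\br{v,n^*-n}=-\br{v(E-1),n}$. So $\ell(w)$ is determined by the values $\br{x,n}=\Lambda(x,w)-\Lambda(x,m)$ for $x\in L$. By Lemma~\ref{finite charges}, $\ell(w)$ takes finitely many values $\ell_1,\dots,\ell_j$. Grouping the terms of $X(\thet_m)$ by this value and using~\eqref{equivariant}, we find series $Y_1,\dots,Y_j$ such that
\begin{equation}\label{diagonal}
X(\thet_{\hat\eta^k(m)})=\sum_{i=1}^jz^{k\ell_i}Y_i\qquad\text{for all }k\ge0.
\end{equation}

Choose $H\ge1$ such that $H(M\cap\bar L_\R)\subseteq\bar L$. Each $\bar\ell_i$ is in $\im(E-1)$, so $z^{H\ell_i}=\sigma^{n_i}z^{x_i}$ for some $n_i\in N$ and $x_i\in L$. For suitable $W$-fixed points $\kappa_i\in S$, we can write
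\[
\prod_{i=1}^j\Bigl(z^{\kappa_i}\prod_{x'\in Wx_i}(T-\sigma^{n_i}z^{x'})\Bigr)=\sum_kX(c_k)T^k,
\]
where each $c_k$ is a combination of elements of $R$ with Laurent monomials in the $\sigma_i$ as coefficients. This polynomial vanishes at each $z^{H\ell_i}$. By~\eqref{diagonal} and the injectivity of $X$, we have $\sum_kc_k\thet_{\hat\eta^{Hk}(m)}=0$. Setting all $\sigma_i=1$ and applying~\ref{M Phi} completes the proof.
\end{proof}

\subsection{Zamolodchikov integrability}

Suppose $I=I_\bullet\sqcup I_\circ$ and $b_{ij}=0$ whenever $i$ and $j$ have the same color. For $i\in I_\bullet$, set $\Gamma_{ij}=[b_{ij}]_+$ and $\Delta_{ij}=[-b_{ij}]_+$. For $i\in I_\circ$, set $\Gamma_{ij}=[-b_{ij}]_+$ and $\Delta_{ij}=[b_{ij}]_+$. The matrix $B$ is \emph{recurrent} if mutating at all indices of either color gives $-B$, or equivalently if $\Gamma\Delta=\Delta\Gamma$. In this case, mutating at $I_\bullet$ and then at $I_\circ$ is a mutation symmetry $\kk$. The cluster variables obtained by iterating it form the \emph{$T$-system}
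\[
T_i(t+1)T_i(t-1)=\prod_jT_j(t)^{\Gamma_{ij}}+\prod_jT_j(t)^{\Delta_{ij}}.
\]
Here $T_i(t)$ is defined for odd $t$ if $i\in I_\bullet$ and for even $t$ if $i\in I_\circ$, and the values at times $-1$ and $0$ are the $z_i$. The automorphism $\Phi^{-1}$ takes $T_i(t)$ to $T_i(t+2)$.

A recurrent $B$ is \emph{affine~$\boxtimes$~finite} if $2-\Gamma$ is a direct sum of Cartan matrices of affine type and $2-\Delta$ is a Cartan matrix of finite type. (Exchanging the colors exchanges $\Gamma$ and $\Delta$.) For skew-symmetric $B$, the following theorem is the conjecture of~\cite{GP}.

\begin{Theorem}\label{T thm}
Suppose $B$ is affine~$\boxtimes$~finite. Then $\Theta=M$, and a power of $\kk$ is a twist. For each $i\in I$, there are Laurent polynomials $J_0,\dots,J_r$ in the initial cluster, not all zero, such that $\sum_{k=0}^rJ_k\,T_i(t+2k)=0$ for all $t$ at which $T_i(t)$ is defined.
\end{Theorem}

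\begin{proof}
We may assume that $B$ is connected. At each step of $\kk$, the mutation map at an index $k$ negates $m_k$. It adds $m_k\Gamma_{kj}$ to $m_j$ if $m_k\ge0$, and it adds $m_k\Delta_{kj}$ to $m_j$ if $m_k\le0$. Thus it acts on weights as a simple reflection for $2-\Gamma$ in the first case and for $2-\Delta$ in the second.

We first show that $\Theta=M$, using an argument familiar from tropical $Y$-systems~\cite{Nakanishi}. The matrix $\Gamma+\Delta$ is irreducible and commutes with $\Delta$, so its positive eigenvector is an eigenvector of $\Delta$. Therefore all components of $\Delta$ have the same largest eigenvalue $2\cos(\pi/\mathsf h)$, and so the same Coxeter number $\mathsf h$. Alternating $\mathsf h$ times between the reflections of the two colors gives a reduced word for the longest element of the Weyl group of $2-\Delta$ \cite[Chapter~V, \S6, Exercise~2]{Bourbaki}. Start with $m\in M$ whose coordinates are all negative. Along this word, the reflected coordinate is always negative, and the final vector has positive coordinates. So a mutation map takes $m$ into $D$, and $m\in\Theta$ by~\ref{M F}. Since $\Theta$ contains the lattice points of $D$ and is closed under addition, $\Theta=M$.

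For each component $\alpha$ of $\Gamma$, let $\nu_\alpha$ be an integer row vector that is positive on $\alpha$, is zero elsewhere, and satisfies $\nu_\alpha\Gamma=2\nu_\alpha$. Let $\lambda_\alpha\in M$ agree with $\nu_\alpha$ on $I_\bullet$ and with $-\nu_\alpha$ on $I_\circ$. The vector $\lambda=\sum_\alpha\lambda_\alpha$ is fixed by $\eta$, and the mutated coordinate is positive at every step. So $\lambda$ lies in an open domain for each power of $\kk$. The linear maps on these domains are the powers of the bipartite Coxeter element $E$ of $2-\Gamma$.

Given $m$, apply the reflections of the two colors alternately. Let $y(t)$ be the vector of coordinates reflected at step $t\ge0$, extended by zero to the other color, and define $y(-1)$ by $m=y(0)-y(-1)$. Then
\[
y(t+1)+y(t-1)=y(t)\Gamma\qquad\text{and}\qquad mE^k=y(2k)-y(2k-1).
\]
The matrix $\Gamma$ is diagonalizable, with integer entries and eigenvalues in $[-2,2]$. By Kronecker's theorem, each eigenvalue is twice the cosine of a rational multiple of~$\pi$. The eigenvalues $\pm2$ are simple on each component. So $y(t)$ is a periodic sequence plus $t$ times the restriction of $\sum_\alpha\beta_\alpha\nu_\alpha$ to the color of step $t$, and all values of the $\beta_\alpha$ arise. If $2k$ is a common period of the periodic parts, then $m(E^k-1)=2k\sum_\alpha\beta_\alpha\lambda_\alpha$. Thus $\im(E^k-1)$ is the span of the $\lambda_\alpha$, which contains $\lambda$ and is fixed by $E$. So the $k$th power of $\kk$ is a twist.

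Apply Theorem~\ref{twist thm} to this twist, and let $\Psi=\Phi^{kH}$. For $0\le j<kH$, the element $\Phi^j(z_i)=\bar\thet_{\eta^j(f_i)}$ is annihilated by $P_j(\Psi)$ for a nonzero polynomial $P_j$ whose coefficients are Laurent polynomials fixed by $\Psi$. The product of the $P_j(\Psi)$ commutes with $\Psi$, so it annihilates $\Phi^j(z_i)$ for all $j\in\Z$. This is the required recurrence.
\end{proof}

We conclude by computing $W$ for $Q$-systems. That characters of a Lie group should appear here is expected from the relation between $Q$-systems and Toda Hamiltonians (see~\cite{DK,Williams}).

\begin{Example}\label{all W}
Let $\mathsf C=[c_{ij}]$ be a Cartan matrix of finite type, and let $B=\left[\begin{smallmatrix}0&\mathsf C\\-\mathsf C&0\end{smallmatrix}\right]$, with indices $i\bullet$ and $i\circ$. This matrix is affine~$\boxtimes$~finite, and the components of $\Gamma$ are the double edges $\{i\bullet,i\circ\}$. Set $\lambda_i=f_{i\bullet}-f_{i\circ}$ and $\delta_i=e_{i\bullet}+e_{i\circ}$. Then $\kk$ is a twist, and the $\lambda_i$ span both the image and the kernel of $E-1$. By Lemma~\ref{twist lem}, $\A=\{\lambda_i\}$ is non-intersecting and spans $\bar L_\R$. We show that its group $W$ is the Weyl group of $\mathsf C$.

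By Theorem~\ref{main}(3), the orbit of $p\in S$ consists of the vectors $p+\hat n$ such that $\zeta^n$ occurs in $F_p$ and $n$ is a nonnegative combination of the $\delta_i$. Setting the variables other than $\zeta_{i\bullet}$ and $\zeta_{i\circ}$ to zero restricts the scattering diagram to that of Example~\ref{Kronecker} (see~\cite{Muller}). This turns $F_{\lambda_i}$ into $1+\zeta_{i\circ}+\zeta^{\delta_i}$, and it turns $F_{\lambda_j}$ into $1$ for $j\ne i$. In particular, $\lambda_i+\hat\delta_i\in W\lambda_i$.

The differences $gp-p$, for $g\in W$ and $p\in S$, span the cone of the simple roots of $W$, with a suitable choice of sign. We have just seen that they also span the cone of the $\hat\delta_i$. So the simple roots are proportional to the $\hat\delta_i$, and the simple reflections satisfy $s_i\lambda_i=\lambda_i+\hat\delta_i$ and $s_i\lambda_j=\lambda_j$ for $j\ne i$. Now $\hat\delta_j=(0,\delta_j)-\sum_kc_{jk}\lambda_k$. The vector $(0,\delta_j)\in L$ is fixed by $W$, because $\sigma^{\delta_j}=\chi_{p+(0,\delta_j)}/\chi_p$ for $p$ far into the interior of $\C$. Therefore $s_i\hat\delta_j=\hat\delta_j-c_{ji}\hat\delta_i$, as claimed.
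\end{Example}

\end{document}
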